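\documentclass[letterpaper]{article}
\usepackage[margin=1.3in]{geometry}
\usepackage{amssymb,amsthm,amsmath}
\usepackage[boxed]{algorithm2e}
\usepackage{hyperref}

\newenvironment{definition}[1][Definition]{\begin{trivlist}
\item[\hskip \labelsep {\bfseries #1}]}{\end{trivlist}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\diam}{\operatorname{diam}}

\title{Optimal Tree Embeddings in an Ordinal World}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider $N$ agents in a hidden metric space, each of whom reveals only a ranking of the others by distance. From these rankings alone, we sample in polynomial time a spanning tree that stretches every distance by $O(\log N)$ in expectation, for every metric that agrees with the rankings. This is the guarantee of Fakcharoenphol, Rao and Talwar, and it cannot be improved even when all distances are known. It follows from a structure theorem: every profile of rankings determines one explicit metric of which all consistent metrics are locally concave distortions, up to an absolute constant.

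As a consequence, the best ordinal approximation factor of \emph{every} problem that minimizes a non-negative combination of distances equals, up to $O(\log N)$, its best factor on hierarchies with unknown heights. We obtain ordinal $O(\log N)$-approximations for oblivious network design and universal TSP, both optimal even with full information, and for min-sum clustering into equal parts. Exact rankings are essential: if they may err by a factor $1+\epsilon$, the best possible stretch is $N^{\Theta(\epsilon)}$ up to polylogarithmic factors.
\end{abstract}

\section{Introduction}
People find it much easier to say which of two options is closer than to say how far away either one is. Anshelevich and Sekar~\cite{AS16a,AS16b} built a model of graph optimization on this observation. The nodes are agents, the edge weights form a hidden metric, and the algorithm sees only how each agent ranks the others. They showed that this information yields constant-factor approximations for the maximization versions of matching, clustering and the traveling salesman problem, even under a truthfulness requirement.

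Behind these results lies a broader question: \emph{how much of the theory of metric approximation algorithms survives when distances are replaced by rankings?} So far it has been answered one problem at a time. We show that probabilistic embedding into trees, one of the most general tools of that theory, survives with only a constant-factor loss.

\paragraph{Minimization in an ordinal world}
When weight is to be maximized, the triangle inequality often makes a uniformly random solution a good starting point. Minimization offers no such help, since a single bad edge can cost arbitrarily more than the optimum. Small errors also compound. If $y$ is closer to $x$ than to $z$, we may conclude that $x$ and $z$ are at most twice as far apart as $y$ and $z$, and repeating this inference loses a factor of two each time. Doubling of this kind is responsible for the exponential lower bound on serial dictatorship in metric matching~\cite{CFFHT}.

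With full information, a standard approach is to replace the metric by a random tree that preserves distances to within $O(\log N)$ in expectation~\cite{Bartal,FRT}. These trees come from cutting the space with balls of uniformly random radius. That step has no obvious ordinal counterpart, because a ranking does not show where the gaps between distances lie. Cutting at a random \emph{rank} can separate two agents at distance zero, which already makes the expected stretch infinite.

\paragraph{Model and Problem Statements}
We use the model of~\cite{AS16a,AS16b}. There is a set $\cN$ of $N\ge2$ agents and a hidden metric $w$ on $\cN$. Throughout, a metric may assign distance zero to distinct points. We study the following problems.
\begin{description}
\item[Tree Embedding] Output a random spanning tree $T$ on $\cN$. Let $w_T(u,v)$ be the $w$-length of the path from $u$ to $v$ in $T$. The tree has \emph{stretch} $\sigma$ if $E[w_T(u,v)]\le\sigma\,w(u,v)$ for all $u,v$.
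\item[Oblivious Network Design] Fix a path between every two agents. Afterwards, traffic demands arrive, together with a non-decreasing subadditive function $f$ with $f(0)=0$. An edge $e$ that carries $q$ units costs $w(e)f(q)$. The benchmark is the best routing for these demands. Steiner tree, Steiner forest and uniform buy-at-bulk are special cases.
\item[Universal TSP] Fix a cyclic order of $\cN$. Afterwards, a set $S\subseteq\cN$ arrives and is visited in that order. The benchmark is the shortest tour of $S$.
\item[Min $k$-Sum Clustering] Given $k$ dividing $N$, split $\cN$ into $k$ parts of equal size so that the total distance within parts is minimum.
\item[Linear Problems] Given a finite family $\mathcal Z$ of non-negative vectors indexed by pairs of agents, choose $z\in\mathcal Z$ to minimize $\langle z,w\rangle=\sum_e z_e w(e)$. Matchings, tours, clusterings and $k$-median solutions all form such families.
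\end{description}

\subsubsection*{Algorithmic Framework}
Each agent $x$ submits a strict order $\succ_x$ of $\cN$, nearest first and beginning with $x$ itself. A metric $w$ is \emph{consistent} with this profile if $y\succ_x z$ implies $w(x,y)\le w(x,z)$. Agents may thus break ties as they like. An \emph{ordinal} algorithm sees the profile but not $w$. It is an $\alpha$-approximation if its expected cost is at most $\alpha$ times the optimum for every consistent $w$. The metric, and any demands that arrive later, are independent of the algorithm's random choices.

\subsection*{Our Contributions}
Table~\ref{tab} lists the guarantees. The main result, Theorem~\ref{thm:tree}, is an efficient ordinal tree embedding with stretch $O(\log N)$. The algorithm never learns the length of any tree edge, and one distribution serves all consistent metrics. We know of no earlier non-trivial bound for this problem.

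\begin{table}[tb]
\centering
\begin{tabular}{|l|c|c|}
\hline
\textbf{Problem} & \textbf{Ordinal (this paper)} & \textbf{Full Information}\\
\hline
Tree Embedding & $O(\log N)$ & $\Theta(\log N)$ \cite{Bartal,FRT}\\
\hline
Oblivious Network Design & $O(\log N)$ & $\Theta(\log N)$ \cite{AA97,FRT,BCK}\\
\hline
Universal TSP & $O(\log N)$ & $\Theta(\log N)$ \cite{SS,BCK}\\
\hline
Min $k$-Sum Clustering & $O(\log N)$ & ---\\
\hline
Any Linear Problem (*) & between $\alpha$ and $O(\alpha\log N)$ & ---\\
\hline
\end{tabular}
\caption{Guarantees of randomized algorithms. In the first three rows, ordinality costs only a constant factor. (*) Here $\alpha$ is the best factor achievable on a known hierarchy with unknown heights.}
\label{tab}
\end{table}

The embedding comes from Theorem~\ref{thm:universal}, which describes what rankings reveal about a metric. From any profile we compute a non-zero metric $\delta$ such that every consistent $w$ satisfies
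\[
w(u,z)\ \le\ \max\Big\{1,\ 64\,\frac{\delta(u,z)}{\delta(u,v)}\Big\}\cdot w(u,v)
\qquad\text{whenever }\delta(u,v)>0 .
\]
As one moves away from any agent, the hidden distances grow at most linearly in $\delta$. This is the rate that random partitions can tolerate. A partition at $t$ times the $\delta$-distance of a pair separates that pair with probability roughly $1/t$, and separating it costs $O(t)$ times its hidden distance.

Our algorithms take the rankings as reported. We make no claim of truthfulness, so our results concern the price of ordinality alone. The gap between truthful and non-truthful algorithms raised in~\cite{AS16b} is not settled here.

\noindent\textbf{Techniques:} We collect all the factor-two inferences described above in a directed graph on pairs of agents, and give a pair length $2^{-t}$ if it is $t$ steps from a fixed root. Two facts make this useful. First, a shortest path from the root to a short pair reflects every larger ball around that pair, which gives the linear growth. Second, the lengths satisfy $\rho(x,z)\le2\max\{\rho(x,y),\rho(y,z)\}$. By a classical lemma of Frink~\cite{Frink}, such a function is within a factor $4$ of a metric. The constant $2$ that rankings provide is the largest for which a lemma of this kind holds~\cite{Schroeder}, and Theorem~\ref{thm:noise} shows that the embedding has the same threshold.

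\subsection{Related Work}
The closest work is that of Anshelevich and Sekar~\cite{AS16a,AS16b}, whose model we adopt. Abramowitz and Anshelevich~\cite{AA18} treat further maximization problems, and~\cite{survey} surveys the wider literature on distortion. For minimization in the same model, the nearest-neighbor heuristic~\cite{RSL} gives $O(\log N)$ for a single tour or spanning tree. Ghassemi, Seddighin and Seddighin~\cite{GSS} study the minimum spanning tree problem and prove a deterministic lower bound approaching $3/2$. These results concern total weight and do not control the distances between pairs. Burkhardt et al.~\cite{Burkhardt} study clustering from rankings together with distance queries.

In one-sided metric matching~\cite{CFFHT,ACR}, agents rank items and the items rank nothing. Charikar et al.~\cite{CHHHR} recently obtained distortion $O(N^{\log_4 3})$ there. That model provides less information than ours, and our results do not apply to it.

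Probabilistic tree embeddings were developed by Bartal~\cite{Bartal}, who also proved the $\Omega(\log N)$ lower bound. The optimal upper bound is due to Fakcharoenphol, Rao and Talwar~\cite{FRT}, building on the random partitions of~\cite{CKR}. We use their partitions unchanged, applied to $\delta$. The reductions from network design and universal TSP to trees are those of~\cite{AA97} and~\cite{SS}; see also~\cite{GHR}. The matching lower bounds are in~\cite{BCK}.

In the language of metric analysis, Theorem~\ref{thm:universal} says that the identity map from $\delta$ to $w$ obeys a quasisymmetry-type inequality with linear growth. Classical results that pass from order-preserving conditions to quasisymmetry need assumptions such as connectedness and doubling~\cite{TV,Heinonen}. We need none, because we construct the source metric ourselves.

\section{Preliminaries}\label{sec:prelim}

\subsection{Hierarchies}
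\begin{definition}{(Hierarchy)}
A hierarchy $\cH$ is a family of non-empty subsets of $\cN$, called clusters, that contains $\cN$ and all singletons, and in which any two clusters are nested or disjoint. The children of a cluster are its maximal proper sub-clusters.
\end{definition}

\begin{definition}{(Heights)}
A height function assigns a non-negative number to each cluster, is monotone under inclusion, and vanishes on singletons. It defines a metric in which the distance between $u$ and $v$ is the height of the smallest cluster containing both.
\end{definition}

The $w$-diameter is a height function, and we denote its metric by $w_\cH$. For every hierarchy $\cH$ and spanning tree $T$ we have $w_\cH\ge w$ and $w_T\ge w$. We write $h_N=1+\frac12+\dots+\frac1N$, and $y\succeq_x z$ if $y\succ_x z$ or $y=z$.

\subsection{Three Classical Tools}
The following lemmas are known. Appendix~\ref{app:prelim} proves them for completeness.

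\begin{lemma}[Frink~\cite{Frink}]\label{lem:frink}
Let $\rho\ge0$ be symmetric, with $\rho(x,x)=0$ and $\rho(x,z)\le2\max\{\rho(x,y),\rho(y,z)\}$ for all $x,y,z$. Let $\delta$ be the shortest-path metric of the complete graph with edge lengths $\rho$. Then $\delta\le\rho\le4\delta$.
\end{lemma}

\begin{lemma}[\cite{CKR,FRT}]\label{lem:frt}
Let $\delta$ be a metric on a set $S$ of at most $N$ points. Draw a uniformly random order $\pi$ of $S$ and an independent uniform $\beta\in[1,2]$. Let $c_i(x)$ be the first point in $\pi$ whose distance from $x$ is at most $\beta2^{-i}$. Then for all $u,v\in S$,
\[
\sum_{i\ge0}2^{-i}\Pr[c_i(u)\ne c_i(v)]\le h_N\,\delta(u,v).
\]
\end{lemma}

\begin{lemma}\label{lem:match}
Place equally many red and blue tokens on the nodes of a rooted tree. Without knowing edge lengths, one can match red tokens to blue tokens so that, for every edge, the number of pairs crossing it is the absolute difference between the numbers of red and blue tokens below it.
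\end{lemma}

\section{A Universal Metric for the Rankings}\label{sec:universal}

In this section, a \emph{pair} is a set of two distinct agents.

\begin{algorithm}[htbp]
Create a directed graph with one node for each pair\;
for all distinct $x,y,z$ with $x\succ_y z$, add the arcs $\{x,y\}\to\{y,z\}$ and $\{x,z\}\to\{y,z\}$\;
fix any agent $o$, let $o'$ be the agent that $o$ ranks last, and call $\{o,o'\}$ the root\;
let $\ell(e)$ be the number of arcs on a shortest path from the root to $e$, or $\infty$ if there is none\;
set $\rho(e)=2^{-\ell(e)}$ for every pair $e$, and $\rho(x,x)=0$\;
return the shortest-path metric $\delta$ on $\cN$ with edge lengths $\rho$.
\caption{Universal Metric}
\label{alg:universal}
\end{algorithm}

\begin{theorem}\label{thm:universal}
For every profile, Algorithm~\ref{alg:universal} computes in polynomial time a metric $\delta$ that has values in $[0,1]$ and is not identically zero. For every consistent $w$ and all agents $u,v,z$ with $\delta(u,v)>0$,
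\begin{equation}\label{eq:universal}
w(u,z)\le\max\Big\{1,\ 64\,\frac{\delta(u,z)}{\delta(u,v)}\Big\}\cdot w(u,v).
\end{equation}
\end{theorem}

We first record the properties of the graph that the proof uses.

\begin{proposition}\label{prop:arcs}
Let $w$ be consistent with the profile.
\begin{enumerate}
\item If $e\to f$ is an arc, then $e$ and $f$ share an agent and $w(e)\le2w(f)$.
\item For all $x,y,z$, we have $\rho(x,z)\le2\max\{\rho(x,y),\rho(y,z)\}$.
\item If $z\ne u$ and $u$ prefers both members of a pair $f$ to $z$, then $\ell(u,z)\le\ell(f)+2$.
\end{enumerate}
\end{proposition}
\begin{proof}
(1) If $x\succ_y z$, then $w(x,y)\le w(y,z)$, and so $w(x,z)\le w(x,y)+w(y,z)\le2w(y,z)$.

(2) We may assume that $x,y,z$ are distinct. Whichever of $x$ and $z$ is preferred by $y$, there is an arc from $\{x,z\}$ to $\{x,y\}$ or to $\{y,z\}$. The head of that arc has level at most $\ell(x,z)+1$.

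(3) Write $f=\{a,b\}$ with $a\succ_u b\succ_u z$. Then $b\ne u$. Either $a=u$ and $f=\{u,b\}$, or $f\to\{u,b\}$ is an arc. In both cases $\{u,b\}\to\{u,z\}$ is an arc.
\end{proof}

Part (1) compares a pair with the root. The next lemma is the heart of the argument. It shows that the same levels also compare a pair with every longer pair at the same agent.

\begin{lemma}\label{lem:local}
Let $u,v,z$ be distinct, with $v\succ_u z$ and $\ell(u,v)<\infty$. Then $\ell(u,z)<\infty$, and every consistent $w$ satisfies
\[
w(u,z)\le2^{\,\ell(u,v)-\ell(u,z)+4}\,w(u,v).
\]
\end{lemma}
\begin{proof}
Let $t=\ell(u,v)$, and let $f_0\to f_1\to\dots\to f_t$ be a shortest path from the root to $f_t=\{u,v\}$. Then $\ell(f_j)=j$, and Proposition~\ref{prop:arcs}(1) gives
\begin{equation}\label{eq:path}
w(f_j)\le2^{t-j}w(u,v)\qquad(0\le j\le t).
\end{equation}
Call an agent $x$ \emph{outer} if $z\succeq_u x$. Neither $u$ nor $v$ is outer.

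\textbf{Case I: no $f_j$ contains an outer agent.} Proposition~\ref{prop:arcs}(3), applied to $f_0$, gives $\ell(u,z)\le2$. Since $o$ ranks $o'$ last,
\[
w(u,z)\le w(o,u)+w(o,z)\le2w(f_0)\le2^{t+1}w(u,v),
\]
and $t+1\le t-\ell(u,z)+4$.

\textbf{Case II: some $f_j$ contains an outer agent.} Let $s$ be the last such index, and let $x\in f_s$ be outer. Then $s<t$ and $f_{s+1}$ has no outer agent, so Proposition~\ref{prop:arcs}(3) gives $\ell(u,z)\le s+3$.

Consecutive pairs on the path share an agent. Viewed as edges on $\cN$, the pairs $f_s,\dots,f_t$ therefore form a connected graph, which contains both $x$ and $u$. Consistency, the triangle inequality and~\eqref{eq:path} now give
\[
w(u,z)\le w(u,x)\le\sum_{j=s}^{t}w(f_j)\le2^{t-s+1}w(u,v),
\]
and $t-s+1\le t-\ell(u,z)+4$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:universal}]
The graph has $O(N^3)$ arcs and every finite level is below $N^2$, so the algorithm runs in polynomial time. By Proposition~\ref{prop:arcs}(2) and Lemma~\ref{lem:frink}, we have $\rho/4\le\delta\le\rho\le1$. In particular $\delta(o,o')\ge1/4$.

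Suppose that $\delta(u,v)>0$, so that $u\ne v$ and $\ell(u,v)<\infty$. If $z\succeq_u v$, then $w(u,z)\le w(u,v)$. Otherwise Lemma~\ref{lem:local} applies, and
\[
w(u,z)\le16\,\frac{\rho(u,z)}{\rho(u,v)}\,w(u,v)\le64\,\frac{\delta(u,z)}{\delta(u,v)}\,w(u,v).\qedhere
\]
\end{proof}

\section{Ordinal Tree Embeddings}\label{sec:tree}

\subsection{The Optimal Embedding}
We partition the agents at geometrically decreasing $\delta$-scales. Two points need care.

First, Theorem~\ref{thm:universal} says nothing about pairs with $\delta(u,v)=0$. Call the classes of the equivalence relation $\delta=0$ the \emph{zero classes}. We keep each of them together and recurse inside it.

Second, the hidden diameters of nested clusters need not decrease, since $w$ could be the uniform metric. We must therefore limit the number of edges on a tree path. For this we use the heavy-child rule of~\cite{ST}.

\begin{algorithm}[htbp]
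\textbf{Split}$(S)$: record $S$ as a cluster, and stop if $|S|=1$\;
\Indp
run Algorithm~\ref{alg:universal} on the rankings restricted to $S$, obtaining $\delta$\;
draw $\pi$ and $\beta$, and define $c_0,c_1,\dots$ as in Lemma~\ref{lem:frt}\;
let $\cP_i$ be the partition of $S$ by the value of $(c_0,\dots,c_i)$\;
record the parts of $\cP_0,\cP_1,\dots$ as clusters, until the parts are the zero classes\;
call \textbf{Split} on each zero class\;
\Indm
\textbf{Main}: call \textbf{Split}$(\cN)$, and let $\cH$ be the set of recorded clusters\;
\Indp
for each non-singleton cluster, mark one of its largest children as heavy\;
let each agent lead its singleton, and let every other cluster have the leader of its heavy child\;
let $T$ join the leader of each cluster to the leaders of its non-heavy children\;
return $\cH$ and $T$.
\caption{Ordinal Tree Embedding}
\label{alg:tree}
\end{algorithm}

\begin{theorem}\label{thm:tree}
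Algorithm~\ref{alg:tree} is ordinal and runs in polynomial time. It returns a hierarchy $\cH$ and a spanning tree $T$ of depth at most $\log_2N$. For every consistent $w$ and all $u,v\in\cN$,
\[
E[w_\cH(u,v)]\le\sigma_N\,w(u,v)\qquad\text{and}\qquad E[w_T(u,v)]\le\sigma_N\,w(u,v),
\]
where $\sigma_N=4\log_2N+2^{12}h_N=O(\log N)$.
\end{theorem}

\begin{proof}
\textbf{The hierarchy.} Consider one call with $|S|\ge2$. Since $\delta\le1$, we have $\cP_0=\{S\}$. Every part of $\cP_i$ has $\delta$-diameter at most $2\beta2^{-i}\le2^{2-i}$. Agents at $\delta$-distance zero have the same balls and are never separated.

All values of $\delta$ are multiples of $2^{-N^2}$. The parts are therefore the zero classes after $O(N^2)$ steps, and only $O(N^2)$ bits of $\beta$ matter. The zero classes are proper subsets of $S$, because $\delta$ is not identically zero. So there are $O(N)$ calls, and $\cH$ is a hierarchy. The sets on which \textbf{Split} is called, and their metrics, do not depend on the random choices.

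\textbf{The tree.} A cluster with $m$ children contributes $m-1$ edges, so $T$ has $N-1$ edges. Let $u$ belong to a cluster $K$. Following the leaders of the clusters between $\{u\}$ and $K$ gives a path from $u$ to the leader of $K$. Hence $T$ is a spanning tree.

This path has one edge for each cluster $K'\subseteq K$ in which $u$ belongs to a non-heavy child, and that edge has both ends in $K'$. A non-heavy child has at most half the size of its parent, so there are at most $\log_2N$ such clusters $K'$.

\textbf{Diameters of clusters.} Fix $u\ne v$. Exactly one call has $u,v\in S$ and $\delta(u,v)>0$, and we work in that call. The restriction of $w$ to $S$ is consistent with the restricted rankings, so~\eqref{eq:universal} holds on $S$. Put $\lambda=w(u,v)/\delta(u,v)$.

If $K'$ is the part of $\cP_i$ containing $u$, then every $z\in K'$ has $\delta(u,z)\le2^{2-i}$. By~\eqref{eq:universal}, it has $w(u,z)\le w(u,v)+2^{8-i}\lambda$. Therefore
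\begin{equation}\label{eq:diam}
\diam_w(K')\le2w(u,v)+2^{9-i}\lambda .
\end{equation}
If instead $K'$ lies inside the zero class of $u$, then~\eqref{eq:universal} gives $\diam_w(K')\le2w(u,v)$. The same bounds hold with $u$ and $v$ exchanged.

\textbf{The stretch.} Let $I\ge1$ be the first index with $c_I(u)\ne c_I(v)$. Lemma~\ref{lem:frt} gives $E[2^{-I}]\le h_N\,\delta(u,v)$, that is,
\begin{equation}\label{eq:EI}
E[2^{-I}\lambda]\le h_N\,w(u,v).
\end{equation}
The smallest cluster $K$ containing both $u$ and $v$ is a part of $\cP_{I-1}$. By~\eqref{eq:diam} and~\eqref{eq:EI},
\[
E[w_\cH(u,v)]\le(2+2^{10}h_N)\,w(u,v)\le\sigma_N\,w(u,v).
\]

Now take the path from $u$ to the leader of $K$. Its at most $\log_2N$ edges correspond to distinct clusters $K'$ with $u\in K'\subseteq K$. Each $K'$ lies inside the zero class of $u$ or is a part of some $\cP_i$ with $i\ge I-1$, and each $i$ occurs at most once. The length of the path is thus at most
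\[
2\log_2N\cdot w(u,v)+\lambda\sum_{i\ge I-1}2^{9-i}=2\log_2N\cdot w(u,v)+2^{11}\,2^{-I}\lambda .
\]
The same holds for $v$. Adding the two bounds and applying~\eqref{eq:EI} proves that $E[w_T(u,v)]\le\sigma_N\,w(u,v)$.
\end{proof}

The order $\log N$ is optimal. There are $N$-point metrics on which every distribution over dominating tree metrics has stretch $\Omega(\log N)$, even when the metric is known~\cite{Bartal}.

\subsection{Imprecise Rankings}
Call $w$ \emph{$\epsilon$-consistent} if $y\succ_x z$ implies $w(x,y)\le(1+\epsilon)\,w(x,z)$. One might expect a small fixed $\epsilon$ to cost a constant factor. In fact it costs a polynomial one.

\begin{theorem}\label{thm:noise}
Let $0<\epsilon\le1$. An ordinal algorithm achieves stretch $O(N^{\epsilon}\log^2N)$ on all $\epsilon$-consistent metrics. For every odd $N\ge5$, there is a profile on which every random spanning tree has stretch at least $N^{\epsilon/16}/8$ for some $\epsilon$-consistent metric.
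\end{theorem}

The proof is in Appendix~\ref{app:noise}.

\section{Ordinal Algorithms for Other Problems}\label{sec:apps}

\subsection{All Linear Problems}
A \emph{hierarchy algorithm} for a family $\mathcal Z$ receives a hierarchy, but no heights, and outputs a random $z\in\mathcal Z$. It is an $\alpha$-approximation if its expected cost is at most $\alpha$ times the optimum under every height function. This special case determines the power of rankings up to a logarithmic factor.

\begin{theorem}\label{thm:reduction}
Let $\mathcal Z$ be any linear problem. If it has an $\alpha$-approximate hierarchy algorithm, then it has an ordinal $\alpha\sigma_N$-approximation. If it has an ordinal $\alpha$-approximation, then it has an $\alpha$-approximate hierarchy algorithm. Both reductions take polynomial time.
\end{theorem}
\begin{proof}
For the first statement, run the hierarchy algorithm on the output $\cH$ of Algorithm~\ref{alg:tree}. Let $z^*$ be optimal for $w$. Since $w_\cH$ comes from a height function and dominates $w$,
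\[
E\langle z,w\rangle\le E\langle z,w_\cH\rangle\le\alpha\,E\langle z^*,w_\cH\rangle\le\alpha\sigma_N\langle z^*,w\rangle .
\]
For the second, let each $x$ rank each $y$ by the size of the smallest cluster containing both, with ties broken arbitrarily. The metric of every height function is consistent with this profile, so we may run the ordinal algorithm on it.
\end{proof}

Some problems, such as $k$-median, need numbers even on hierarchies. For these, one number per agent is enough.

\begin{corollary}
Suppose that a linear problem has an $\alpha$-approximation on known tree metrics. Then it has an $\alpha\sigma_N$-approximation that uses the rankings and at most one non-adaptive distance query per agent.
\end{corollary}
\begin{proof}
Ask each non-root agent for the distance to its parent in $T$. This determines $w_T$. Solve the problem on $w_T$, and repeat the calculation above with $w_T$ in place of $w_\cH$.
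\end{proof}

\subsection{Oblivious Network Design}
Removing an edge $e$ from $T$ leaves two components. We say that $e$ \emph{separates} a pair if its members lie in different components.

\begin{theorem}
Routing all traffic along $T$ is an ordinal $\sigma_N$-approximation for Oblivious Network Design.
\end{theorem}
\begin{proof}
Let $q_g$ be the load of edge $g$ in an optimal routing. A demand that uses $e\in T$ in our routing must use, in the optimal routing, some edge $g$ that $e$ separates. The load of $e$ is therefore at most the sum of $q_g$ over these edges. Since $f$ is monotone and subadditive, our cost is at most
\[
\sum_{e\in T}w(e)\sum_{g\text{ separated by }e}f(q_g)=\sum_g f(q_g)\,w_T(g).
\]
Its expectation is at most $\sigma_N\sum_gf(q_g)\,w(g)$.
\end{proof}

\subsection{Universal TSP}
For a vector $z$ on pairs, let $z[e]$ be its total on the pairs separated by $e\in T$. Then
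\begin{equation}\label{eq:cuts}
\langle z,w\rangle\le\langle z,w_T\rangle=\sum_{e\in T}w(e)\,z[e].
\end{equation}
Suppose that for every $T$, our solution satisfies $E[z[e]\mid T]\le\alpha\,z^*[e]$ for all $e\in T$, where $z^*$ is optimal. Then~\eqref{eq:cuts} and Theorem~\ref{thm:tree} show that it is an $\alpha\sigma_N$-approximation. This condition does not mention the edge lengths.

\begin{theorem}
A depth-first preorder of $T$ is an ordinal $\sigma_N$-approximation for Universal TSP.
\end{theorem}
\begin{proof}
The agents below an edge $e$ form an interval of the order. If $S$ has members on both sides of $e$, then our tour crosses $e$ exactly twice, and every tour of $S$ crosses it at least twice. Otherwise our tour does not cross $e$. So the condition holds with $\alpha=1$.
\end{proof}

\subsection{Min $k$-Sum Clustering}
\begin{theorem}
There is an efficient ordinal $2\sigma_N$-approximation for Min $k$-Sum Clustering.
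\end{theorem}
\begin{proof}
Let $\gamma=N/k$. List the agents in depth-first preorder of $T$, choose a uniformly random residue modulo $\gamma$, and call the $k$ agents at those positions \emph{centers}. Put one red token on each agent and $\gamma$ blue tokens on each center, and match them by Lemma~\ref{lem:match}. The agents matched to the same center form one part.

Fix $e\in T$ with $s$ agents below it, and let $r=s\bmod\gamma$. We verify the condition after~\eqref{eq:cuts} with $\alpha=2$.

\textbf{Our solution.} The number $m$ of centers below $e$ is $\lfloor s/\gamma\rfloor+1$ with probability $r/\gamma$, and $\lfloor s/\gamma\rfloor$ otherwise. Hence
\[
E|s-\gamma m|=2r(\gamma-r)/\gamma .
\]
Exactly $|s-\gamma m|$ agents are separated from their centers by $e$. Every separated pair within a part contains one of these agents. The expected number of such pairs is thus at most $2r(\gamma-r)$.

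\textbf{Any solution.} Let $\phi$ be the $\gamma$-periodic function with $\phi(a)=a(\gamma-a)$ for $0\le a\le\gamma$. If $a,b\ge0$ and $a+b\le\gamma$, then $\phi(a+b)=\phi(a)+\phi(b)-2ab$. Since $\phi(-a)=\phi(a)$, the case of residues with $a+b>\gamma$ reduces to this one, so $\phi$ is subadditive. If part $j$ has $s_j$ agents below $e$, then the number of separated pairs within parts is
\[
\sum_j\phi(s_j)\ge\phi(s)=r(\gamma-r).\qedhere
\]
\end{proof}

\section{Conclusion}
Rankings cannot tell us how long any edge is. They do bound how fast distances can grow around each agent, and a single computable metric captures that bound. This is enough to recover optimal tree embeddings, and with them a general method for minimization from ordinal information.

Two questions remain. The logarithm is necessary for the oblivious problems in Table~\ref{tab}, but we do not know whether it is necessary in Theorem~\ref{thm:reduction}. Our construction also lets an agent's report affect its own edges, and we do not know what stretch a truthful mechanism can achieve.

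\appendix
\section{Appendix: Proofs from Section~\ref{sec:prelim}}\label{app:prelim}

\begin{proof}[Proof of Lemma~\ref{lem:frink}]
Clearly $\delta\le\rho$. For a sequence $x_0,\dots,x_m$ with $m\ge2$, put $\rho_j=\rho(x_{j-1},x_j)$ and $\Delta=\rho(x_0,x_m)$. We show by induction on $m$ that
\[
\Delta\le2\rho_1+4\sum_{j=2}^{m-1}\rho_j+2\rho_m ,
\]
which implies $\rho\le4\delta$. The inequality holds if $\Delta\le2\rho_1$ or $\Delta\le2\rho_m$, and this covers $m=2$. Assume that neither is the case.

For every $p$, either $\Delta\le2\rho(x_0,x_p)$ or $\Delta\le2\rho(x_p,x_m)$. The first alternative fails for $p\le1$ and holds for $p=m-1$. Take the least $p$ for which it holds. Then $2\le p\le m-1$, and the second alternative holds at $p-1$. Hence
\[
\Delta\le\rho(x_0,x_p)+\rho(x_{p-1},x_m).
\]
Both subsequences have between $2$ and $m-1$ steps. Applying the induction hypothesis to each and adding proves the claim.
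\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:frt}]
For $c\in S$, let $m_c$ and $M_c$ be the smaller and the larger of $\delta(c,u)$ and $\delta(c,v)$. Then $M_c-m_c\le\delta(u,v)$. Number the points $1,2,\dots$ in non-decreasing order of $m_c$.

Suppose that $c_i(u)\ne c_i(v)$, and let $c$ be whichever of these two points comes earlier in $\pi$. Then $m_c\le\beta2^{-i}<M_c$, and $c$ is first in $\pi$ among the points $1,\dots,c$. These two events are independent. The second has probability $1/c$. The first has probability $2^i$ times the length of $[m_c,M_c)\cap[2^{-i},2^{1-i})$. Multiplying by $2^{-i}$ and summing over $i$ and $c$ gives at most
\[
\sum_c\frac{M_c-m_c}{c}\le h_N\,\delta(u,v).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:match}]
Process the nodes from the leaves up. At each node, match red and blue tokens that are still unmatched in its subtree until one color runs out. The tokens left over are exactly those whose pairs cross the edge above that node.
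\end{proof}

\section{Appendix: Proofs from Section~\ref{sec:tree}: Imprecise Rankings}\label{app:noise}

We prove the two halves of Theorem~\ref{thm:noise}.

\subsection*{Upper Bound}
Let $w$ be $\epsilon$-consistent and put $\kappa=2+\epsilon$. Every arc $e\to f$ now satisfies $w(e)\le\kappa\,w(f)$. In the proof of Lemma~\ref{lem:local}, the two cases bound $w(u,z)$ by
\[
2(1+\epsilon)\,\kappa^t\,w(u,v)\le\kappa^{t+2}w(u,v)
\quad\text{and}\quad
(1+\epsilon)\sum_{j=s}^t\kappa^{t-j}\,w(u,v)\le\kappa^{t-s+1}w(u,v),
\]
respectively. The lemma therefore holds with base $\kappa$ in place of $2$. Since $\kappa\le2^{1+\epsilon}$, inequality~\eqref{eq:universal} becomes
\begin{equation}\label{eq:noisy}
w(u,z)\le2\max\Big\{1,\ 64\,\frac{\delta(u,z)}{\delta(u,v)}\Big\}^{1+\epsilon}w(u,v).
\end{equation}

We change Algorithm~\ref{alg:tree} so that it never separates a pair at a scale far above its distance. Let $\delta_i$ be the shortest-path metric obtained from $\delta$ by setting all lengths below $2^{-i}/N$ to zero. Then $\delta_i\le\delta\le\delta_i+2^{-i}$. Compute $c_i$ using $\delta_i$. The parts of $\cP_i$ now have $\delta$-diameter at most $5\cdot2^{-i}$, and the call still ends with the zero classes.

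Fix $u,v$ with $\delta(u,v)>0$, and define $I$ and $\lambda$ as before. We always have $2^{-I}\le N\delta(u,v)$. Lemma~\ref{lem:frt}, applied to $\delta_i$, gives $2^{-i}\Pr[I=i]\le h_N\delta(u,v)$ for each $i$. Only $O(\log N)$ indices have $\delta(u,v)\le2^{-i}\le N\delta(u,v)$, and the smaller scales contribute at most $\delta(u,v)$ in total. Hence
\[
E[2^{-I}]=O(\log^2N)\,\delta(u,v).
\]

Every cluster on the path from $u$ to $v$ has $\delta$-diameter at most $10N\delta(u,v)$. So the exponent in~\eqref{eq:noisy} costs a factor $O(N^\epsilon)$, and~\eqref{eq:diam} holds up to that factor. The calculation in Theorem~\ref{thm:tree} then gives stretch $O(N^\epsilon\log^2N)$. \qed

\subsection*{Lower Bound}
The agents are the $N$th roots of unity, and they rank one another by Euclidean distance. Let $\eta=\epsilon/16$, and let $F(p)=p|p|^\eta$ be the radial stretch map of $\mathbb C$. For each agent $a$, define the metric
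\[
w_a(x,y)=|F(x-a)-F(y-a)| .
\]

\textbf{Each $w_a$ is $\epsilon$-consistent.} We use the inequality
\[
t\,|t^\eta-1|\le2\eta\,|t-1|\qquad(0\le t\le2).
\]
For $t\le1$ it follows from $1-t^\eta\le\eta\ln(1/t)\le\eta(1/t-1)$. For $t\ge1$ it follows from $t^\eta-1\le\eta(t-1)$.

Let $p\ne q$ be complex numbers, and put $\Delta=|p-q|$ and $m=\max\{|p|,\Delta\}$. We claim that
\[
(1-4\eta)\,\Delta m^\eta\le|F(p)-F(q)|\le(1+4\eta)\,\Delta m^\eta .
\]
By homogeneity we may assume $m=1$. Then $|p|,|q|\le2$. Whether $|p|=1$ or $\Delta=1$, both $|p|$ and $|q|$ are within $\Delta$ of $1$. Thus $|F(p)-p|$ and $|F(q)-q|$ are each at most $2\eta\Delta$, which proves the claim.

For fixed $p$, the quantity $\Delta m^\eta$ increases with $\Delta$. Since $(1+4\eta)/(1-4\eta)\le1+\epsilon$, the metric $w_a$ is $\epsilon$-consistent.

\textbf{Some path is long.} We use a winding argument in the spirit of~\cite{RR}. Since $N$ is odd, each ordered pair of agents has a signed angle in $(-\pi,\pi)$, which changes sign when the pair is reversed. Given a spanning tree $T$, choose a real function $\Theta$ on the agents whose increments along the edges of $T$ are these angles.

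Let $a^+$ be the agent following $a$ on the circle. The differences $\Theta(a^+)-\Theta(a)$ sum to zero, so one of them is not $2\pi/N$. For this $a$, the tree path from $a$ to $a^+$ cannot stay in the open half circle centered at $a$, because angles there add up exactly. The path therefore visits an agent $q$ with $|q-a|\ge\sqrt2$, and its $w_a$-length is at least $w_a(a,q)\ge1$.

For any distribution over trees, some fixed agent $a$ has this property with probability at least $1/N$. As $w_a(a,a^+)\le(2\pi/N)^{1+\eta}$, the stretch under $w_a$ is at least
\[
\frac1N\Big(\frac N{2\pi}\Big)^{1+\eta}\ge\frac{N^{\eta}}8 .
\]
This completes the proof. \qed

\end{document}
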